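\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\N}{\mathfrak{F}}
\newcommand{\ph}{\varphi}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\title[Twists of Every Order and the Hilbert Property]%
{Twists of Every Order with Positive Rank and the Hilbert Property}
\author{Claude}
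\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a modular abelian variety. We construct one number field $k$
such that, for every finite abelian group $G$, infinitely many
$G$-extensions $L/k$ have all characters of $G$ occurring in $A(L)$.
We deduce the Hilbert property over $k$ for cyclic quotients of powers
of an elliptic curve. Over $\Q$ the same varieties show that a conjecture
of David, Fearnley and Kisilevsky and a conjecture of Corvaja and Zannier
cannot both be true.
\end{abstract}

\maketitle

\section{Introduction.}

Let $E/\Q$ be an elliptic curve with $L$-function $\sum a_mm^{-s}$.
For a primitive Dirichlet character $\chi$ of conductor $\mathfrak f_\chi$
put $L(E,s,\chi)=\sum\chi(m)a_mm^{-s}$, and write
\[
\N_E(n,X)=\#\{\chi\text{ of order }n\mid \mathfrak f_\chi\le X,\
L(E,1,\chi)=0\}.
\]
By Kato's theorem \cite[Cor.~14.3]{Kato}, $L(E,1,\chi)=0$ whenever $\chi$
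occurs in $E(\overline\Q)\otimes\C$.

Random matrix theory suggests that $\N_E(n,X)$ is roughly $X^{1/2}$ when
$\phi(n)=2$, grows very slowly when $\phi(n)=4$, and is bounded when
$\phi(n)\ge6$ (see \cite{DFK}, \cite{FKK}, and \cite{MR} for a different
heuristic). In particular, David, Fearnley and Kisilevsky conjecture:
\begin{quote}
(DFK) \ If $\ell\ge7$ is prime, then $\N_E(\ell,X)$ is bounded.
\end{quote}

Fearnley, Kisilevsky and Kuwata \cite{FKK} produced vanishing cubic twists
from rational points on a $K3$ surface. Over a field containing $\sqrt{-3}$
they showed that every elliptic curve gains rank in infinitely many cyclic
cubic extensions. The analogue of their surface for characters of order
$n\ge 2$ is
\[
S_n=\bigl(E\otimes_\Z\Z[\zeta_n]\bigr)/\langle\zeta_n\rangle ,
\]
a variety of dimension $\phi(n)$. Their method depends on an elliptic
fibration, which is not available for larger $n$. We shall find points on
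$S_n$ by other means.

A variety $S/k$ has the \emph{Hilbert property} if $S(k)$ remains Zariski
dense after removing the images of $Y_i(k)$ for any finite family of
finite surjections $Y_i\to S$ of degree at least $2$, with $Y_i$ integral.
This is a birational property. The conjecture of Corvaja and Zannier
\cite{CZ}, in the form stated in \cite{GH}, is:
\begin{quote}
(CZ) \ A smooth projective simply connected variety over a number field
$k$ with Zariski dense $k$-points has the Hilbert property over $k$.
\end{quote}
Its weaker \emph{potential} form allows a finite extension of $k$.

Our main results (proved in \S4, \S6 and \S5) are the following.

\begin{mainthm}\label{thm:A}
Let $A/\Q$ be a non-zero abelian variety isogenous to a product of
quotients of $J_1(N)$. There is a number field $k$ such that, for
\emph{every} finite abelian group $G\neq 1$, there are infinitely many
linearly disjoint $G$-extensions $L/k$ for which $A(L)$ is Zariski dense
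in $\Res_{L/k}A$. In particular every character of $G$ occurs in
$A(L)\otimes\C$. If $G$ is cyclic, the number of $G$-extensions with this
property whose conductor has norm at most $X$ is
$\gg X^{1/[k:\Q]-\epsilon}$.
\end{mainthm}

This applies to every product of elliptic curves over $\Q$. Nothing is
assumed about ranks, torsion or residual representations, and neither $k$
nor the exponent depends on $G$.

\begin{mainthm}\label{thm:B}
Let $E/\Q$ be an elliptic curve whose mod $p$ Galois representation is
surjective for every prime $p$. There are a number field $k$ and a finite
set $\Sigma$ of primes such that $S_n$ has the Hilbert property over $k$
for every $n\ge2$ which is not a power of a prime in $\Sigma$.
\end{mainthm}

The hypothesis holds for $100\%$ of elliptic curves \cite{Duke}.

\begin{mainthm}\label{thm:C}
Let $E/\Q$ have positive rank and let $n\ge2$. A smooth projective model
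of $S_n$ is simply connected and has Zariski dense rational points. If it
has the Hilbert property over $\Q$, then $\N_E(n,X)$ is unbounded.
Consequently at least one of \textup{(DFK)} and \textup{(CZ)} is false.
\end{mainthm}

For example, take $E:y^2+y=x^3-x$, which satisfies the hypotheses of both
theorems \cite[5.5.6]{Serre}. The potential form of (CZ) holds for $S_\ell$
for all large primes $\ell$, whereas (DFK) would make each of these
varieties a counterexample to (CZ) over $\Q$.

We do not decide which conjecture fails. Nor do we settle the question
left open in \cite{FKK}, whether $\N_E(3,X)$ is unbounded for every $E/\Q$.
In \S7 we obtain $\N_E(3,X)\gg X^{1/2}$ for \emph{all} curves having one of
infinitely many $j$-invariants.

\section{Small Orders and Ring Class Characters}

For small orders one can use curves of genus at most one on $S_n$. This is
done in \cite{FKK} for $n=3$ and by Kisilevsky and Kuwata \cite{KK} for
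$n=6$. Such curves also underlie the proofs of the Hilbert property for
Kummer surfaces of products, by Demeio \cite{Dem}, and for Kummer varieties
of hyperelliptic Jacobians, by Gvirtz-Chen and Huang \cite{GH}.

Over an imaginary quadratic field satisfying the Heegner hypothesis, the
twists of $L(E,s)$ by ring class characters have sign $-1$. So the
vanishing of these $L$-values is classical, and Mazur and Rubin \cite{MR2}
proved a counterpart for Selmer groups. The issue in Theorem~\ref{thm:A} is
the existence of points. Cornut \cite{Cor} and Vatsal \cite{Vat} proved
that Heegner points are non-trivial in towers, where the order of the
character grows.

For characters of fixed order, Kriz and Nordentoft \cite{KN} extended the
congruence of \cite[\S3]{FKK} to a theory of measures on infinite products
of cyclic $p$-groups. They also announced a version for ring class
characters. Fischer and Nordentoft \cite{FN} treat several forms at once
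and non-cyclic groups. Lemma~\ref{lem:ramsey} is a variant of the principle
of \cite{KN} that such a measure cannot vanish at too many characters.

That method needs auxiliary primes whose Euler factor is a $p$-adic unit.
For small $p$ there may be none. We avoid this by forming a combination of
four CM points for which the factor $T_q-2$ becomes $T_q-1$. It is then a
unit at primes $q$ which split in the $p$-division field, and such primes
always exist. Lemma~\ref{lem:primepower} adapts Kolyvagin's local
computation (see \cite{Gross}) to split primes.

\section{Relations among CM Points}

Let $\mathcal Y$ be $X_1(N)$ or $X_0(N)$, with Jacobian $J/\Q$. Fix
finitely many pairwise non-isogenous simple quotients $\ph_i:J\to B_i$
over $\overline\Q$. Put
\[
B=\prod B_i,\qquad \ph=(\ph_i),\qquad R=\End(B)=\prod\End(B_i).
\]
Let $f_i$ be the cusp form obtained by pulling back a non-zero invariant
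differential on $B_i$. Choose a prime $r\equiv1\bmod 12$ dividing neither
$N$ nor the index of the first non-zero Fourier coefficient of any $f_i$.
Choose primes $s_1\equiv1$ and $s_2\equiv-1\bmod 8Nr$, and let
$K=\Q(\sqrt{-s_1s_2})$. All primes dividing $Nr$ split in $K$.

Let $\EE$ be an elliptic curve over the Hilbert class field $H$ of $K$
with $\End(\EE)=\OO_K$. Give it a level structure: a point of order $N$ in
the case of $X_1(N)$, and an $\OO_K$-stable cyclic subgroup of order $N$
in the case of $X_0(N)$. Let $F\supset H$ be a number field over which
this structure, $B$, $\ph$ and the elements of $R$ are defined. For a
finite subgroup $C\subset\EE$ of order prime to $N$, let
$x(C)\in\mathcal Y(\overline\Q)$ be the point given by $\EE/C$.

Write $G_F$ for the absolute Galois group. It acts on the torsion of $\EE$
through a character $\rho:G_F\to\widehat\OO_K^\times$ with open image
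\cite[\S4.5]{Serre}, and $\sigma x(C)=x(\rho(\sigma)C)$. Suppose that
$q=\pi\bar\pi$ is a split prime not dividing $\#C$, with
$\pi\equiv1\bmod N$. Then $\pi$ identifies $\EE/\EE[\pi]$ with $\EE$,
respecting the level structure, so that $x(C+\EE[\pi])=x(\pi C)$. Let
$\DD_q$ be the set of the $q-1$ subgroups of order $q$ other than
$\EE[\pi]$ and $\EE[\bar\pi]$. We obtain
\begin{equation}\label{eq:hecke}
T_q\,x(C)=x(\pi C)+x(\bar\pi C)+\sum_{D\in\DD_q}x(C+D).
\end{equation}
For a product $Q$ of distinct such primes, let $\DD_Q$ be the set of sums
$\sum_{q\mid Q}D_q$ with $D_q\in\DD_q$. The group
\[
\Delta_Q=(\OO_K/Q)^\times/(\Z/Q)^\times\cong\prod_{q\mid Q}\Z/(q-1)
\]
acts simply transitively on $\DD_Q$.

Let $a\in\Z_r^\times$ have order $12$. Let $\alpha\in\widehat\OO_K^\times$
have component $(a,a^{-1})$ at $r$ and component $1$ elsewhere, so that
$\alpha\bar\alpha=1$. Fix a subgroup $C_0$ of order $r$ which is not
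$\OO_K$-stable. Its orbit under $\alpha$ has six elements. For a subgroup
$D$ of order prime to $Nr$, define $z(D)\in J(\overline\Q)$ by
\[
z(D)=\sum_{i\bmod 6}c_i\,x(\alpha^iC_0+D),\qquad
(c_0,\dots,c_5)=(1,1,0,-1,-1,0).
\]
The coefficients have sum zero and satisfy $c_{i-1}+c_{i+1}=c_i$.

\begin{lem}\label{lem:norm}
Let $Q$ be a product of distinct split primes $q=\pi\bar\pi$ with
$\pi\equiv\alpha\bmod Nr\#D$. Then
\[
\sum_{D'\in\DD_Q}z(D+D')=\prod_{q\mid Q}(T_q-1)\,z(D).
\]
\end{lem}

\begin{proof}
Call the left side $Z_Q$, and let $q\mid Q$. The elements $\pi$ and
$\bar\pi$ fix $D$, permute $\DD_{Q/q}$, and act on $\EE[r]$ as $\alpha$
and $\alpha^{-1}$. Since $c_{i-1}+c_{i+1}=c_i$, formula \eqref{eq:hecke}
gives $T_qZ_{Q/q}=Z_{Q/q}+Z_Q$. Now use induction.
\end{proof}

\begin{lem}\label{lem:primes}
Let $p$ be any prime and let $j,t\ge1$. There is a set of positive density
of primes $q$ such that $q=\pi\bar\pi$ with $\pi\equiv\alpha\bmod t$,
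$q\equiv1\bmod p^j$, and $T_q-2\in p^j\End_\Q(J)$.
\end{lem}

\begin{proof}
The field $M=\Q(J[p^j])$ is unramified outside $Np$. It is therefore
unramified at one of $s_1,s_2$, and $K\cap M=\Q$. Let $M_0$ be its maximal
abelian subfield. Replace $t$ by a multiple so that $Np^j\mid t$ and
$M_0\subset\Q(\mu_t)$. Let $K_t$ be the ray class field of $K$ modulo $t$.
Then $K_t\cap KM\subset KM_0$.

The class of the ideals $(\pi)$ with $\pi\equiv\alpha\bmod t$ gives an
element of $\Gal(K_t/K)$. It fixes $\mu_t$, because $\alpha\bar\alpha=1$.
Hence it extends to an automorphism of $K_tM$ which is trivial on $M$. By
Chebotarev's theorem, a positive density of primes $q$ have the form
$\pi\bar\pi$ with $\pi\equiv\alpha\bmod t$ and split completely in $M$.
They satisfy $q\equiv1\bmod Np^j$, so the Eichler--Shimura relation shows
that $T_q=2$ on $J[p^j]$.
\end{proof}

Let $\Omega/F$ be the abelian extension generated by the fields of
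definition of all finite subgroups of $\EE$ of order prime to $s_1s_2$.

\begin{lem}\label{lem:torsion}
The torsion subgroup of $B(\Omega)$ is finite. In
$\Lambda=B(\Omega)/\text{\rm torsion}$, the saturation of a finitely
generated subgroup is finitely generated.
\end{lem}

\begin{proof}
For the first assertion we may enlarge $F$ so that $\EE$ and $B$ have good
reduction at primes $v_i\mid s_i$. As $s_i$ ramifies in $K$, the reduction
of $\EE$ is supersingular, and a power of its Frobenius endomorphism is an
integer. Thus $\Omega/F$ is unramified at $v_i$ with finite residue field.
So the prime-to-$s_i$ torsion of $B(\Omega)$ is finite for $i=1,2$.

Let $e$ be the order of the torsion subgroup. If a non-zero multiple of
$b\in B(\Omega)$ is defined over a finite subextension $L$, then so is
$eb$. The second assertion follows from the Mordell--Weil theorem.
\end{proof}

\begin{lem}\label{lem:base}
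There is a subgroup $D_0$ of prime order $m\nmid 6Nrs_1s_2$, not
$\OO_K$-stable, such that $\ph_iz(D_0)$ has infinite order for every $i$.
\end{lem}

\begin{proof}
Let $\mathcal Y'$ classify points of $\mathcal Y$ together with a basis of
the $r$-torsion. A basis of $\EE[r]$ identifies the subgroups $\alpha^iC_0$
with lines in $\F_r^2$. The formula for $z$ then defines a morphism
$\mathcal Y'\to J$, whose value at the point given by $\EE/D$ is $z(D)$.

We claim that its composite with $\ph_i$ is non-constant on each component
of $\mathcal Y'$. Uniformize the component by $\tau\mapsto\C/(\Z+\Z\tau)$.
Since $\SL_2(\F_r)$ is transitive on lines, we can arrange that the four
lines with non-zero coefficient are generated by points $(\tau+b)/r$, with
four distinct residues $b$. If $f_i=\sum a_\nu e^{2\pi i\nu\tau}$, the
pull-back of $f_i\,d\tau$ is
\[
\frac1r\sum_\nu a_\nu\Bigl(\sum_b\pm e^{2\pi i\nu b/r}\Bigr)
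e^{2\pi i\nu\tau/r}\,d\tau .
\]
Four distinct $r$-th roots of unity are linearly independent over $\Q$.
By the choice of $r$ this form is non-zero, which proves the claim.

As $m$ varies, the curves $\EE/D_0$ have different endomorphism rings, so
they give different points of $\mathcal Y'$. The points $\ph z(D_0)$ lie
in $B(\Omega)$. By Lemma~\ref{lem:torsion}, only finitely many of them have
a torsion component.
\end{proof}

From now on $k\subset\Omega$ is the field of definition of $C_0$ and $D_0$
over $F$, and
\[
y=\ph z(D_0)\in B(k).
\]

\section{Rank Growth for Twists of Every Order}

We begin with a combinatorial statement.

\begin{lem}\label{lem:ramsey}
Let $P$ and $M$ be finite abelian $p$-groups. There are integers
$T\ge s\ge1$ with the following property. Let $\psi_i:\Delta_i\to P$
\textup{(}$1\le i\le T$\textup{)} be homomorphisms of finite abelian
groups, and let $\mu:\Delta=\prod\Delta_i\to M$ be any function. Then there
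is a set $I$ of $s$ indices such that $\psi_I(h)=\sum_{i\in I}\psi_i(h_i)$
satisfies
\[
\sum_{\psi_I(h)=g}\mu(h)=0\qquad\text{for all }g\in P,\ g\ne0 .
\]
\end{lem}

\begin{proof}
Let $p^j$ kill $M$. The augmentation ideal of $(\Z/p^j)[P]$ is nilpotent;
say its $d$-th power is zero. For a set $U$ of indices put
\[
\gamma_U=\sum_{h\in\Delta}\mu(h)\otimes
\prod_{i\in U}\bigl([\psi_i(h_i)]-[0]\bigr)\in M\otimes\Z[P].
\]
Then $\gamma_U=0$ for $\#U\ge d$, and
$\sum_h\mu(h)\otimes[\psi_I(h)]=\sum_{U\subset I}\gamma_U$. Let $s$ be a
power of $p$ so large that $p^j\mid\binom su$ for $0<u<d$. The $\gamma_U$
lie in a finite set which does not depend on $T$. By Ramsey's theorem, if
$T$ is large there is a set $I$ of size $s$ such that, for $U\subset I$,
the element $\gamma_U$ depends only on $\#U$. Then
$\sum_{U\subset I}\gamma_U=\gamma_\emptyset$, which is supported at $[0]$.
\end{proof}

Let $k'/k$ be a finite extension. Since $\rho$ has open image, the map
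$G_{k'}\to\Delta_Q$ is onto when all prime factors of $Q$ are large. We
use only such $Q$. A surjection $\psi:\Delta_Q\to G$ then cuts out a
$G$-extension $L/k$ inside $\Omega$, linearly disjoint from $k'$. For
$D\in\DD_Q$ we have the point
\begin{equation}\label{eq:w}
w=\sum_{h\in\ker\psi}\ph z(D_0+hD)\in B(L).
\end{equation}
Call $w$ \emph{free} if the map $R[G]\to\Lambda$, $\beta\mapsto\beta w$,
is injective.

\begin{prop}\label{prop:free}
For every finite abelian group $G$ and every $k'$, one can choose $Q$,
$\psi$ and $D$ so that $w$ is free.
\end{prop}

\begin{proof}
For trivial $G$ take $Q=1$. Then $w=y$ is free by Lemma~\ref{lem:base},
because non-zero endomorphisms of $B_i$ are isogenies.

Now write $G=G'\times P$ with $P$ a non-trivial $p$-group. By induction we
have $Q',\psi',D'$ giving a $G'$-extension $L'$ and a free point $w'$. Let
$\beta_1,\dots,\beta_e$ be a $\Z$-basis of $R[G']$. Let $\Lambda_0$ be the
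saturation in $\Lambda$ of the span of the $\beta_\nu w'$. This span has
finite index in $\Lambda_0$ by Lemma~\ref{lem:torsion}. So we may choose
$j$ such that $p^j$ kills $P$ and, for integers $b_\nu$,
\begin{equation}\label{eq:j}
\sum_\nu b_\nu\beta_\nu w'\in p^j\Lambda_0
\quad\Longrightarrow\quad p\mid b_\nu\text{ for all }\nu .
\end{equation}
Put $M=(\Lambda_0/p^j\Lambda_0)^e$, and let $T$ and $s$ be given by
Lemma~\ref{lem:ramsey}.

Apply Lemma~\ref{lem:primes} with $t=NrmQ'$. From the large primes which
it provides, form pairwise coprime squarefree integers $Q_1,\dots,Q_T$
with surjections $\psi_i:\Delta_{Q_i}\to P$. Put $\Delta=\prod\Delta_{Q_i}$
and fix $D''\in\DD_{Q_1\cdots Q_T}$. For $h\in\Delta$ set
\[
u(h)=\sum_{h'\in\ker\psi'}\ph z(D_0+h'D'+hD'').
\]
These points are defined over a field $L''$ with
$\Gal(L''/k)=G'\times\Delta$. Each $T_q-1$ with $q\mid Q_1\cdots Q_T$ is
congruent to $1$ modulo $p^j\End_\Q(J)$. Therefore Lemma~\ref{lem:norm}
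gives
\begin{equation}\label{eq:total}
\sum_{h\in\Delta}u(h)\equiv w' \bmod p^jB(L').
\end{equation}

The subgroup $\Lambda_1\subset\Lambda$ generated by $\Lambda_0$ and
$B(L'')$ is free of finite rank, and $\Lambda_0$ is saturated in it. Choose
a $\Z$-linear projection $\pr:\Lambda_1\to\Lambda_0$, and apply
Lemma~\ref{lem:ramsey} to
\[
\mu(h)=\bigl(\pr(\beta_\nu u(h))\bmod p^j\bigr)_{1\le\nu\le e}.
\]
We obtain a non-empty set $I$, and $\psi_I$ is surjective. Take
$Q=Q'Q_1\cdots Q_T$, $\psi=(\psi',\psi_I)$ and $D=D'+D''$. The point
\eqref{eq:w} satisfies $gw=\sum_{\psi_I(h)=g}u(h)$ for $g\in P$. By the
lemma and \eqref{eq:total}, we have modulo $p^j\Lambda_0$
\[
\pr(\beta_\nu gw)\equiv
\begin{cases}
\beta_\nu w'&\text{if $g$ is the identity,}\\
0&\text{otherwise.}
\end{cases}
\]

Suppose that $\sum b_{\nu,g}\beta_\nu gw=0$ is a non-trivial integral
relation in $\Lambda$. Since $\Lambda$ is torsion-free, we may assume that
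some $b_{\nu,g}$ is prime to $p$. After applying an element of $P$, we may
assume that this $g$ is the identity. Applying $\pr$ now contradicts
\eqref{eq:j}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $\mathcal Y=X_1(N)$, let the $B_i$ represent the geometric simple
factors of $A$, and choose $F$ so that $A$ is $F$-isogenous to a product of
powers of the $B_i$. Let $L$ and $w$ be as in Proposition~\ref{prop:free}.
If $B(L)$ were not dense in $\Res_{L/k}B$, it would be killed by a non-zero
element of $\End_k(\Res_{L/k}B)=R[G]$. This is impossible as $w$ is free.
Density for $A$ follows, and so does the occurrence of every character.
Taking for $k'$ the compositum of the fields already found, we get
infinitely many linearly disjoint $L$.

Let $G$ be cyclic, and consider the last step of the induction. Each $Q_i$
may be taken prime, and we fix one surjection $\Delta_q\to P$ for each
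available prime $q$. Then $L$ depends only on the $s$ primes indexed by
$I$, and different sets of primes give different fields. Every set of $T$
available primes contains a subset of size $s$ for which $B(L)$ has a free
point. By double counting, this holds for a proportion at least
$\binom Ts^{-1}$ of the sets of $s$ available primes up to $x$. This gives
$\gg(x/\log x)^s$ fields. They are tamely ramified at the $s$ primes, and
their remaining conductor is bounded. So their conductors have norm
$\ll x^{s[k:\Q]}$, and the lower bound follows.
\end{proof}

\section{Vanishing Twists and Thin Sets on an Auxiliary Variety}

Let $n\ge2$, $\zeta=\zeta_n$, $\OO=\Z[\zeta]$ and $G=\langle\zeta\rangle$.
Put $V=E\otimes_\Z\OO\cong E^{\phi(n)}$, so that $S_n=V/G$. For a number
field $k$ and a character $\chi:G_k\to G$, let $V_\chi$ be the twist of $V$
with
\[
V_\chi(k)=\{P\in V(\overline\Q)\mid \sigma P=\chi(\sigma)P
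\text{ for all }\sigma\in G_k\}.
\]
This is a finitely generated $\OO$-module. It is infinite exactly when
$\chi$ occurs in $E(\overline\Q)\otimes\C$. The quotient map
$V_\chi\to S_n$ is defined over $k$ and has degree $n$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The set $V(\Q)=E(\Q)^{\phi(n)}$ is dense in $V$, so $S_n(\Q)$ is dense.
Write $V(\C)=\C^{\phi(n)}/\Gamma$. Then $S_n(\C)$ is the quotient of
$\C^{\phi(n)}$ by $\Gamma\rtimes G$. This group is generated by the maps
$v\mapsto\zeta v+\gamma$, each of which has a fixed point. Hence $S_n(\C)$
is simply connected \cite{Arm}. Resolving quotient singularities does not
change the fundamental group \cite[Thm.~7.8]{Kol}.

Suppose that $\N_E(n,X)$ is bounded. By Kato's theorem, only finitely many
characters $\chi_1,\dots,\chi_h$ of order $n$ have $V_\chi(\Q)$ infinite.
Discard the image in $S_n$ of the points with non-trivial stabilizer.
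Discard also the images of the torsion points of degree at most $n$, which
are finite in number by Northcott's theorem.

Any remaining rational point is the image of a point of infinite order in
some $V_\chi(\Q)$. If $\chi$ has order $n$, it is one of the $\chi_i$.
Otherwise its image is a proper subgroup $G'$ of $G$, and the point lifts
to $(V/G')(\Q)$. So the finitely many covers $V_{\chi_i}$ and $V/G'$ show
that $S_n$ does not have the Hilbert property. For the last assertion take
$n=7$.
\end{proof}

\section{The Hilbert Property over a Ring Class Field}

Let $E$ be as in Theorem~\ref{thm:B}, with conductor $N$. It has no complex
multiplication. Apply \S3 with $\mathcal Y=X_0(N)$, $B=E$ and $F=H$. Then
$k$ is the ring class field of $K$ of conductor $rm$. It is solvable over
$\Q$ and unramified at the primes dividing $6N$. So the image of $G_k$ on
$E[p]$ contains the perfect group $\SL_2(\F_p)$ for $p\ge5$, and is
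$\GL_2(\F_p)$ for $p=2,3$. In particular
\begin{equation}\label{eq:irr}
E[p]\text{ is an absolutely irreducible $G_k$-module for every }p .
\end{equation}

Let $k_1\supset k$ be the ray class field of $K$ modulo $Nrm$. Let $\Sigma$
consist of $2$, the primes $p$ with $y\in pE(k_1)$, and those for which
$G_{k_1}\to\GL_2(\Z_p)$ is not onto. It is finite by Lemma~\ref{lem:base}
and Serre's theorem \cite{Serre}.

When $n$ is a prime power, $1-\zeta$ is not a unit and we need more than
positive rank.

\begin{lem}\label{lem:primepower}
Let $n$ be a power of a prime $p\notin\Sigma$, and let $k'/k$ be finite.
There is a character $\chi:G_k\to G$, surjective on $G_{k'}$, such that
$V_\chi(k)$ is infinite and is not contained in $(1-\zeta)V_\chi(k')$.
\end{lem}

\begin{proof}
We have $H^1(\GL_2(\Z/n),E[p])=0$, because the central element $-1$ acts as
$-1$. So the Kummer cocycle of $y$ restricts to a non-zero homomorphism
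$G_{k_1(E[n])}\to E[p]$, which is onto by irreducibility. Hence some element
of $G_{k_1}$ acts on $E[n]$ as
$U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and has
cocycle value outside $(U-1)E[p]$.

Choose a prime $v$ of $k_1$ of degree one with such a Frobenius element.
We take it above a prime $q$ so large that $q$ is unramified in $k_1k'$ and
$E$, $\EE$ have good reduction there. Then $q=\pi\bar\pi$ with
$\pi\equiv1\bmod Nrm$. Also $q\equiv1$ and $a_q\equiv2\bmod n$. The
$p$-part of $E(\F_q)$ is cyclic, and the reduction $\bar y$ is not divisible
by $p$. Therefore
\[
t=\frac{q+1-a_q}{n}\,\bar y
\]
has order exactly $n$.

Let $\chi$ come from a surjection $\Delta_q\to G$, and define $L$ and $w$
as in \eqref{eq:w}. Formula \eqref{eq:hecke} now shows that the trace of
$w$ to $k$ is $(a_q-2)y$. So $w_1=w-\frac{a_q-2}{n}y$ has trace zero.

Fix a place above $v$. There $\EE$ is ordinary. Inertia acts on one of
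$\EE[\pi]$, $\EE[\bar\pi]$ trivially and on the other by the cyclotomic
character. So $\chi$ is surjective on the inertia group, which lies in
$G_{k'}$. All subgroups of order $q$, apart from the kernel of reduction,
reduce to the same \'etale subgroup. Thus for $D\in\DD_q$ and
$C=\alpha^iC_0+D_0$, the point $x(C+D)$ has the same reduction as
$x(\pi C)=x(\bar\pi C)=x(C)$. It follows that every conjugate of $w$
reduces to $\frac{q-1}{n}\bar y$, and every conjugate of $w_1$ reduces to
$t$.

Let $g\in\Gal(L/k)$ satisfy $\chi(g)=\zeta$, and put
\[
P=\sum_{i\bmod n}g^iw_1\otimes\eta_i,\qquad
\eta_i=\frac{1-\zeta^{-i}}{1-\zeta^{-1}}\in\OO .
\]
Since $\eta_{i-1}=\zeta(\eta_i-1)$ and $w_1$ has trace zero, $gP=\zeta P$.
So $P\in V_\chi(k)$. Its reduction is $t\otimes n/(1-\zeta^{-1})$, which is
non-zero because $n/(1-\zeta^{-1})\notin n\OO$. On the other hand, the
action of inertia shows that the reduction of any point of $V_\chi(k')$ is
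fixed by $\zeta$. Hence $P\notin(1-\zeta)V_\chi(k')$.

Finally, the kernel of $1-\zeta$ on $V_\chi(k)$ is isomorphic to
$E(k)[p]=0$. As $1-\zeta$ is injective but not surjective on $V_\chi(k)$,
this group is infinite.
\end{proof}

We use the following theorem of Corvaja, Demeio, Javanpeykar, Lombardo and
Zannier.

\begin{thm}[{\cite[Thm.~1.3]{CDJLZ}}]\label{thm:cdjlz}
Let $A$ be an abelian variety over a number field $k$, and let
$\Gamma\subset A(k)$ be a Zariski dense subgroup. Given finitely many
finite ramified covers of $A$ by normal integral varieties, there is a
coset of a subgroup of finite index in $\Gamma$ no point of which lifts to
a $k$-point of any of them.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Consider finitely many covers $Y\to S_n$ of degree at least $2$. We may
assume each $Y$ normal and geometrically integral. Let $Z$ be the
normalization of $V$ in $k(V)\otimes_{k(S_n)}k(Y)$. The group $G$ acts on
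$Z$ with quotient $Y$, and $Z\to V$ is equivariant. Outside a proper closed
subset, a point of $V_\chi(k)$ whose image in $S_n$ lifts to $Y(k)$ itself
lifts to $Z_\chi(k)$, where $Z_\chi$ is the twist of $Z$. We sort the
covers into three kinds, enlarging a finite extension $k'/k$ as we go.

(1) \emph{$Z$ is geometrically disconnected.} Let $k'$ be a field of
definition of its components. These are disjoint, and $G$ permutes them
transitively. So $Z_\chi(k)$ is empty whenever $\chi$ is surjective on
$G_{k'}$.

(2) \emph{$Z$ is geometrically connected and ramified over $V$.} These
covers will be handled by Theorem~\ref{thm:cdjlz}.

(3) \emph{$Z$ is geometrically connected and \'etale over $V$.} It
corresponds to a proper open subgroup $\mathcal T'$ of the full Tate module
$\mathcal T$ of $V$, stable under $\OO$ and $G_k$. Choose a maximal ideal
$\pp\mid p$ of $\OO$ with $\mathcal T'+\pp\mathcal T\ne\mathcal T$. By
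\eqref{eq:irr}, the module $W=\mathcal T/\pp\mathcal T=E[p]\otimes\OO/\pp$
is irreducible, so $\mathcal T'\subset\pp\mathcal T$. We may replace $Z$ by
the intermediate cover belonging to $\pp\mathcal T$. Its fibre $Z_0$ over
the origin is a $W$-torsor on which $\zeta$ acts affinely. There are two
subcases.

(3a) If $\zeta\not\equiv1\bmod\pp$, then $\zeta$ has a unique fixed point
in $Z_0$, which is therefore $k$-rational. With this origin,
$Z=\pp\otimes_\OO V$. As $\pp$ is a projective module, the image of
$Z_\chi(k)$ is $\pp V_\chi(k)$.

(3b) If $\zeta\equiv1\bmod\pp$, then $n$ is a power of $p$ and
$\pp=(1-\zeta)$. Now $\zeta$ acts on $Z_0$ as translation by a
$G_k$-invariant element of $W=E[p]$, hence trivially. Enlarge $k'$ so that
$Z_0$ has a $k'$-point. Over $k'$ the cover is then equivariantly
isomorphic to $1-\zeta:V\to V$. So the image of $Z_\chi(k)$ lies in
$(1-\zeta)V_\chi(k')$.

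Now choose $\chi$, surjective on $G_{k'}$, with $\Gamma=V_\chi(k)$ infinite.
We use Proposition~\ref{prop:free} if $n$ is not a prime power, and
Lemma~\ref{lem:primepower} if it is. Since $\End(E)=\Z$, the variety $V$
has no proper non-zero $\OO$-stable abelian subvariety. Hence $\Gamma$ is
Zariski dense.

For each $\pp$ arising in (3), the points of $\Gamma$ which lift to the
corresponding covers lie in one proper submodule containing $\pp\Gamma$.
Let $\mathfrak a$ be the product of these $\pp$. By the Chinese remainder
theorem, some coset $P_0+\mathfrak a\Gamma$ avoids all these submodules.
Apply Theorem~\ref{thm:cdjlz} to $\mathfrak a\Gamma$ and to the covers
$Z_\chi\to V_\chi$ of kind (2), translated by $-P_0$. We get a Zariski dense
subset of $V_\chi(k)$ lifting to none of the $Z_\chi(k)$. Its image proves
the Hilbert property for $S_n$.
\end{proof}

\section{An Example - Cubic Twists over $\Q$.}

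The curves for which $\N_E(3,X)\gg X^{1/2}$ is proved in \cite[\S7]{FKK}
have a rational point of order $3$. The following family is instead stable
under quadratic twisting. Put $\tau(v)=2(3-v^2)/(3+v^2)$. For
$u,d\in\Q^\times$ let
\[
E_{u,d}:\quad d\,y^2=(x+2)\bigl(x^3-3x-\tau(u)\bigr),
\]
with origin $(-2,0)$. The $j$-invariant is a non-constant function of $u$,
since the quartic acquires exactly one double root at $u=0$. Unless
$j=0$ or $1728$, every curve over $\Q$ with this $j$-invariant is some
$E_{u,d}$.

Fix $u$ and $d$, and let $c=d(3+u^2)$. For integers $a,b$ with
$a^2+cb^2\neq0$ put
\[
v=u\,\frac{a^2-cb^2}{a^2+cb^2},\qquad
\Phi(a,b)=3(a^2+cb^2)^2+u^2(a^2-cb^2)^2 .
\]
The polynomial $x^3-3x-\tau(v)$ has discriminant $(36v/(3+v^2))^2$. When it
is irreducible, a root $\xi$ generates a cyclic cubic field. The identity
$(\xi+2)(\xi-1)^2=\tau(v)+2$ shows that
\[
P=\Bigl(\xi,\ \frac{24uab}{(a^2+cb^2)(3+v^2)(\xi-1)}\Bigr)
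\]
lies on $E_{u,d}$.

We count the fields as in \cite{FKK}. The quartic form $\Phi$ has non-zero
discriminant. By Stewart and Top \cite[Thms.~1 and 2]{ST}, there is a fixed
$\kappa\in\Q^\times$ such that $\Phi(a,b)=\kappa t$ is soluble for
$\gg X^{1/2}$ squarefree integers $t\le X$. Let $p$ lie outside a finite
set depending only on $u$, $c$ and $\kappa$. If $p\mid t$, then $\tau(v)$
has valuation $-1$, so the cubic is irreducible and $p$ is totally
ramified. If $p\nmid t$, the cubic is $p$-integral and has no triple root
modulo $p$, so $p$ is unramified. The conductor of $\Q(\xi)$ therefore
equals $t$ up to one of finitely many factors. We obtain $\gg X^{1/2}$
distinct fields of conductor at most $X$.

Let $\sigma$ generate $\Gal(\Q(\xi)/\Q)$. If $P-\sigma P$ is torsion, its
order is bounded, so a bounded multiple of $P$ is rational. By the weak
Mordell--Weil theorem this happens for only finitely many fields. For the
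others the cubic characters occur in $E_{u,d}(\Q(\xi))\otimes\C$, and
Kato's theorem gives:

\begin{thm}
For all $u,d\in\Q^\times$ the curve $E=E_{u,d}$ satisfies
$\N_E(3,X)\gg X^{1/2}$. In particular there are infinitely many $j\in\Q$
such that this bound holds for every elliptic curve over $\Q$ with
invariant $j$.
\end{thm}

\end{document}
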